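\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[square,sort,numbers]{natbib}
\usepackage[hidelinks]{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\alloc}{\mathbf{A}}
\newcommand{\agents}{\mathcal{N}}
\newcommand{\mnws}{\ensuremath{\operatorname{MNW}^{\mathrm{short}}}}

\title{Fair Division with Arriving Goods:\\There and Back Again}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many goods change hands when a maximum Nash welfare (MNW) allocation is maintained under binary additive valuations while $m$ goods arrive one by one. The natural rule passes goods along a shortest path to a poorest reachable agent. When no agent needs more than one good, this is the shortest augmenting path protocol for online bipartite matching, which was conjectured in 2009 to make $O(m\log m)$ transfers and is known to make $O(m\log^2 m)$.

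We determine the worst case of this rule, up to constant factors, for every bundle size. If bundles contain at most $L\le\sqrt m$ goods, it is $\Theta(mL\log^2(2m/L^2))$. In particular, shortest augmenting paths cost $\Theta(m\log^2 m)$, so the conjecture is false and the analysis of Bernstein, Holm, and Rotenberg is tight. With no limit on bundle sizes the cost is $\Theta(m^{3/2})$, which is optimal among all algorithms.
\end{abstract}

\section{Introduction}

Fair division of indivisible goods is at its most tractable when every agent simply says which goods she likes. For these \emph{binary additive} valuations, \citet{HPPS20} make a strong case for maximizing Nash welfare: the resulting allocations are efficient and nearly envy-free, and they can be selected in a way that no coalition can manipulate. Their analysis rests on a directed graph that records who likes whose goods. An allocation maximizes Nash welfare exactly when no path in this graph lets a rich agent send a good to a much poorer one, and a flawed allocation is repaired by passing goods along such a path.

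Goods, however, are often not all available at the outset. When a new one appears, restoring optimality may require taking earlier goods away from their owners, and we would like to do this sparingly. The path characterization suggests a rule. Find the poorest agents whom the new good can benefit, directly or through a chain of transfers, and use the shortest such chain.

This rule has a long history under another name. Call the goods clients and the agents servers. If each server needs to take at most one client, the rule is the \emph{shortest augmenting path} (SAP) protocol for online bipartite matching with replacements, a problem introduced by \citet{GKKV95}. \citet{CDKL09} conjectured that SAP makes $O(m\log m)$ replacements over $m$ arrivals, matching the lower bound of \citet{GKKV95}. \citet{BHR19} came within a logarithmic factor by proving $O(m\log^2 m)$. They also studied servers that take many clients, and left a logarithmic gap there as well.

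Our question covers both settings: \emph{how many transfers does it take to maintain maximum Nash welfare along shortest paths?}

\subsection{Our Contribution}

We answer this question up to constant factors. \Cref{thm:matching} shows that SAP can make $\Omega(m\log^2 m)$ transfers, however ties are broken, and even on graphs with a perfect matching. This refutes the conjecture of \citet{CDKL09} and shows that the bound of \citet{BHR19} cannot be improved. The proof builds a network in which the average edge is traversed back and forth $\Omega(\log^2 m)$ times.

\Cref{thm:general} extends the answer to bundles of any size $L$: the worst case is $\Theta(m\ell\log^2(2m/\ell^2))$, where $\ell=\min\{L,\floor{\sqrt m}\}$. The lower bound uses the rigidity of MNW allocations to reset our network and run it again. The upper bound measures progress in the \emph{fractional} MNW allocation. It follows (\Cref{cor:optimal}) that $\Theta(m^{3/2})$ transfers are necessary and sufficient to maintain an MNW allocation, or just to keep the maximum load minimal. The previous bound for the latter task was $O(m^{3/2}\log m)$.

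\subsection{Related Work}

From \citet{HPPS20} we use the description of MNW allocations by paths, which builds on \citet{BKV18}. Like us, they take the set of all agents reachable from a given utility level, and relate integral and fractional MNW allocations. In scheduling, the same allocations are called optimal semi-matchings, and our rule is essentially an offline algorithm of \citet{HLLT06} applied in order of arrival.

The closest results are those of \citet{BHR19}. They prove that SAP uses $O(m\log m/h)$ paths longer than $h$, and hence $O(m\log^2 m)$ transfers. For keeping the maximum load minimal, when its final value is $L$, they prove an upper bound of $O(m\min\{L\log^2 m,\sqrt m\log m\})$ and a lower bound of $\Omega(m\min\{L,\sqrt m\})$. Their ``balanced flow'' is a fractional MNW allocation, and our upper bound adapts their ball-growing argument. What we add there is that the entire MNW allocation is maintained, and that the logarithms vanish as $L$ approaches $\sqrt m$.

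The conjectured $O(m\log m)$ bound does hold in special cases: for clients of degree two~\cite{GKKV95}, for random arrival order~\cite{CDKL09}, and for trees~\cite{BLSZ18}. \citet{BGHKS24} extend the $O(m\log^2 m)$ analysis of SAP to matroid constraints on the servers; since that setting contains ours, \Cref{thm:matching} shows that their bound is tight too. If loads need only be approximately optimal, $O(m)$ transfers suffice~\cite{GKS14,BKPPS17}. Finally, certifying shortest paths by vertex potentials is standard~\cite{EK72}, and forcing repeated use of the same edges goes back to the bad flow networks of \citet{Zad72}.

\section{Preliminaries}

We write $[k]=\set{1,\ldots,k}$, and $\log$ has base $2$. There is a fixed finite set $\agents$ of \emph{agents}. \emph{Goods} $g_1,\ldots,g_m$ arrive in this order, and each good $g$ reveals a nonempty set $N(g)\subseteq\agents$ of agents who \emph{like} it. An \emph{allocation} $\alloc=(A_i)_{i\in\agents}$ gives every good that has arrived to an agent who likes it, and the utility of agent $i$ is $|A_i|$. A \emph{transfer} occurs when a previously allocated good changes owner.

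\begin{definition}[MNW and leximin allocations]
An allocation is a \emph{maximum Nash welfare} (MNW) allocation if it makes as many utilities positive as possible and, among such allocations, has the largest product of positive utilities. It is \emph{leximin} if its utilities, sorted in increasing order, form a lexicographically largest vector.
\end{definition}

The graph $G(\alloc)$ has the agents as vertices. It has an edge from $i$ to $j$ for every good $g\in A_i$ and every $j\in N(g)\setminus\set{i}$. (We direct edges the way goods travel, which is opposite to the convention of \citet{HPPS20}.) To \emph{pass along} a path is to move the good of each of its edges from the tail to the head.

\begin{lemma}[Lemmas 3 and 5 of \citet{HPPS20}]\label{lem:path}
The MNW allocations are exactly the leximin allocations. An allocation $\alloc$ is MNW if and only if $G(\alloc)$ has no path from an agent $i$ to an agent $j$ with $|A_i|\ge|A_j|+2$.
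\end{lemma}

Call a set $X$ of agents \emph{closed} if no edge of $G(\alloc)$ leaves it. A closed set holds precisely the goods $g$ with $N(g)\subseteq X$.

\begin{lemma}\label{lem:closed}
An allocation $\alloc$ is MNW if and only if, for every integer $c\ge0$, there is a closed set $X_c$ with $\set{i:|A_i|>c}\subseteq X_c\subseteq\set{i:|A_i|\ge c}$.
\end{lemma}
\begin{proof}
If $\alloc$ is MNW, let $X_c$ consist of the agents reachable from those with more than $c$ goods, and apply \Cref{lem:path}. Conversely, a path from $i$ to $j$ with $|A_i|\ge|A_j|+2$ would leave $X_c$ for $c=|A_j|+1$.
\end{proof}

In particular, an MNW allocation minimizes the size of the largest bundle. Indeed, if this size is $L$, the goods held by $X_{L-1}$ number more than $(L-1)|X_{L-1}|$ and are liked by nobody else.

\begin{definition}[$\mnws$]
When a good $g$ arrives, let $Y$ be the set of agents reachable from $N(g)$ in $G(\alloc)$, including $N(g)$ itself. The \emph{level} of $g$ is $c=1+\min_{i\in Y}|A_i|$. The rule $\mnws$ takes a shortest path from $N(g)$ to an agent with $c-1$ goods, passes along it, and gives $g$ to its first agent.
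\end{definition}

The number of transfers is the number of edges on the path. The last agent's utility rises from $c-1$ to $c$, and no other utility changes.

\begin{lemma}\label{lem:correct}
The allocation maintained by $\mnws$ is always MNW.
\end{lemma}
\begin{proof}
Suppose it is MNW before a good of level $c$ arrives, and take the sets of \Cref{lem:closed}. For $c'\ge c$, the chosen path ends outside the closed set $X_{c'}$ and therefore avoids it, so $X_{c'}$ still satisfies the lemma afterwards. For $c'<c$, the set $X_{c'}\cup Y$ satisfies it afterwards: this set was closed, its members have at least $c'$ goods, and it contains both $N(g)$ and the path.
\end{proof}

Fix any way of breaking ties among shortest paths. It may be randomized and may depend on everything that has happened so far. Let $R(m,L)$ be the largest expected number of transfers made by $\mnws$ on a fixed sequence of at most $m$ goods whose final MNW allocations have bundles of size at most $L$. Throughout, $m$ is at least a suitable absolute constant, and the constants in asymptotic bounds are absolute.

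\section{Matching Setting}\label{sec:matching}

When $L=1$, every good has level $1$ and $\mnws$ is SAP. The goal of this section is the following result.

\begin{theorem}\label{thm:matching}
$R(m,1)=\Omega(m\log^2 m)$. The bound is attained on instances with a perfect matching between goods and agents.
\end{theorem}

If a good is liked by just two agents, passing it reverses an edge of $G(\alloc)$. We therefore first work with directed graphs and path reversals, and return to goods at the end.

\begin{definition}[Forced plan]
A \emph{plan} consists of an acyclic directed multigraph $H$ and paths $P_1,\ldots,P_q$. Path $P_r$ runs from an \emph{origin} $y_r$ to a \emph{destination} $z_r$; these $2q$ \emph{terminals} are distinct and have degree one. We require that $P_r$ be a directed path in $H_r$, where $H_1=H$ and $H_{r+1}$ is obtained from $H_r$ by reversing $P_r$. The plan is \emph{forced} if, for every $r$, $P_r$ is the unique shortest path in $H_r$ from $y_r$ to $\set{z_r,\ldots,z_q}$. Its \emph{size} is the number of edges of $H$, and its \emph{cost} is the total number of edges on $P_1,\ldots,P_q$.
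\end{definition}

Subdividing every edge into $d$ edges keeps a plan forced and multiplies its size and cost by $d$.

\begin{lemma}\label{lem:plan}
There is a constant $C$ such that, for every power of two $K\ge2$, there is a forced plan with $q$ paths, size $E$ satisfying $q^2\le E\le 2^{CK}$, and cost at least $K^2E/150$.
\end{lemma}

A small example shows how a single edge can be made to work repeatedly.

\begin{example}
Take an edge from $e$ to $f$. For odd $r$, attach $y_r$ to $e$ by an edge and join $f$ to $z_r$ by a path of length $2r$. For even $r$, exchange the roles of $e$ and $f$. It is always slightly shorter to cross the edge to $z_r$ than to head for $z_{r+1}$, so the edge is reversed $q$ times.
\end{example}

The example is wasteful, because the long exit paths are used only once. We will build the exits out of edges that are themselves being reused. Picture many long \emph{rails} that rise over time at different paces. A path descends through a stack of rails, each slower than the one above it. A fast rail overtakes a slow one just once, so an edge between them points uphill both before its use and, being reversed, after its use. It is therefore never a shortcut. As a rail rises, it is traversed in longer and longer pieces, and this lets it serve at $K$ different scales.

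\begin{proof}[Proof of \Cref{lem:plan}]
We first construct a plan whose edges have nonnegative integer weights. Let $K=2^I$ and $T=K^2\cdot11^{2K}$. Define the continuous, strictly increasing function
\[
F(x)=4^{\floor{x}}\bigl(1+3(x-\floor{x})\bigr),\qquad x\in\mathbb{R}.
\]

\paragraph{Rails.} There is a rail for every \emph{type} $k\in\set{0,\ldots,I-1}$, \emph{pace} $v\in[2K-2]$, and integer \emph{offset} $b$ with $-T<b\le T$. It is a path on its own vertices $0,1,\ldots,12\cdot2^k4^K$, with edges of weight $1$ that we orient below. In \emph{round} $t\in[T]$, the \emph{stage} of this rail is the integer $s$ nearest to $(t-b)/11^v$, which is unique because $11^v$ is odd. Its \emph{range} in stage $s$ is the interval
\[
\bigl[F(s/2^k),\,F((s+1)/2^k)\bigr].
\]

\paragraph{Routes.} There is a \emph{route} for every tuple $(t,u,j,a)$ of integers with
\[
t\in[T],\qquad K\le u<2K,\qquad 0\le j<K,\qquad 0\le a<4^{K-j}.
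\]
We call $t$ its round and $j$ its \emph{scale}. List the routes as $P_1,\ldots,P_q$ in nondecreasing order of rounds. A route has \emph{legs} $n=K-1,\ldots,1$, which it visits in this order. For leg $n$, put
\begin{equation}\label{eqn:leg}
k=\floor{\log n},\qquad v=u-n,\qquad s=2^k(k+j)+(n-2^k),\qquad w=3\cdot2^k4^j.
\end{equation}
The leg is the interval $[4aw,(4a+1)w]$ of the rail with type $k$, pace $v$, and offset $b=t-s\cdot11^v$. This rail exists because $0\le s<K^2$, and it is long enough because $4w\cdot4^{K-j}=12\cdot 2^k4^K$. In round $t$ it is in stage $s$, and we say that the leg \emph{belongs} to that stage.

We record three consequences of \eqref{eqn:leg}.
\begin{enumerate}
\item[(a)] A rail and a stage $s$ determine $n$, $j$, $u$, and $t$. Hence the legs belonging to one stage of one rail differ only in $a$. They have the same round and length $w$, and consecutive ones are separated by $3w$ edges.
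\item[(b)] On a given rail, $j=\floor{s/2^k}-k$ does not decrease with the stage, so the length of an earlier leg divides that of a later leg. The endpoints of a leg are consecutive multiples of its length. Hence an earlier leg is either contained in a later one or shares no edge with it.
\item[(c)] Consider a route in its own round. The range of the rail of leg $n$ has width $3\cdot4^{k+j}/2^k=w$. Its lower end is $F(x_n)$, where $x_n=k+j-1+n/2^k$, and its upper end is $F(x_{n+1})$, where $x_{n+1}$ is given by the same formula with $k=\floor{\log(n+1)}$. These ranges thus tile the interval from $F(x_1)=4^j$ to $F(x_K)=K^24^j$.
\end{enumerate}

\paragraph{The graph.} Orient a rail edge toward its larger endpoint if an even number of legs contain it, and toward its smaller endpoint otherwise. Suppose the legs are reversed in the order of their routes. Just before a given leg is reversed, the direction of each of its edges is determined by the parity of the number of legs, from this one onward, that contain the edge. By (b), this number is the same for all edges of the leg. So at that moment the leg is a directed path. Call its first vertex its \emph{top} and its last vertex its \emph{bottom}.

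For each route $P_r$, of scale $j$, we add new terminals $y_r,z_r$ and the following new edges:
\begin{itemize}
\item an \emph{entry} of weight $0$ from $y_r$ to the top of leg $K-1$;
\item for $2\le n\le K-1$, a \emph{link} of weight $0$ from the bottom of leg $n$ to the top of leg $n-1$;
\item a \emph{drain} of weight $4^j$ from the bottom of leg $1$ to $z_r$.
\end{itemize}
Every link increases the pace by one, so each route is a simple path and the resulting graph $H$ is acyclic. We have defined a plan.

By (c), a route of scale $j$ has weight $K^24^j$. The weights of all routes thus sum to $TK^44^K$. The total weight $W$ of the edges of $H$ satisfies
\begin{equation}\label{eqn:weight}
W\le 2T\cdot2K\cdot\sum_{k=0}^{I-1}12\cdot2^k4^K+TK^24^K\le49\,TK^24^K,
\end{equation}
where the second term accounts for the drains.

\paragraph{Heights.} For each round $t$ we assign a \emph{height} $p_t$ to every rail vertex, according to the current stage of its rail. If no leg belongs to this stage, all vertices of the rail get the lower end of the range. Otherwise, the tops of the legs belonging to the stage get the upper end and their bottoms get the lower end. We interpolate linearly between consecutive such vertices, and keep the height constant after the last one. Destinations have height $0$.

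Heights lie in the current range and depend only on the stage, so $p_t$ is nondecreasing in $t$. By (a) and (c), the heights of adjacent rail vertices differ by $1$ inside the legs of the current stage, and by at most $1/3$ elsewhere. The next lemma is the overtaking property described above.

\begin{lemma}\label{lem:cross}
Let $(e,f)$ be a link of a route of round $t$, and let $t'\in[T]$.
\begin{enumerate}
\item If $t'\le t$, then $p_{t'}(e)\le p_{t'}(f)$. The inequality is strict if the rail of $f$ is in different stages in rounds $t'$ and $t$.
\item If $t'\ge t$, then $p_{t'}(e)\ge p_{t'}(f)$. The inequality is strict if the rail of $e$ is in different stages in rounds $t'$ and $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (c), $p_t(e)=p_t(f)=F(x)$ for some $x$. Let the rail of $e$ have type $k$ and pace $v$, and put $\delta=2^{-k}$. The rail of $f$ has pace $v+1$ and some type $k'\in\set{k,k-1}$, so $\delta'=2^{-k'}\le2\delta$. From round $t$ to round $t'$, the stages of these two rails change by the integers $\alpha$ and $\beta$ nearest to $(t'-t)/11^v$ and $(t'-t)/11^{v+1}$, respectively. Write $p_{t'}(e)=F(x+\xi)$ and $p_{t'}(f)=F(x+\eta)$. Then
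\[
\alpha\delta\le\xi\le(\alpha+1)\delta\qquad\text{and}\qquad(\beta-1)\delta'\le\eta\le\beta\delta'.
\]
Moreover, $\xi=0$ if $\alpha=0$, and $\eta=0$ if $\beta=0$.

If $\beta=0$, both claims follow, since $\xi\le0$ when $\alpha\le0$ and $\xi>0$ when $\alpha>0$. If $\beta\ne0$, then $|t'-t|/11^v>11(|\beta|-1/2)$, so $|\alpha|\ge11|\beta|-5\ge2|\beta|+4$. For $t'>t$ this gives $\xi\ge\alpha\delta>2\beta\delta\ge\eta$. For $t'<t$ it gives $-\xi\ge(|\alpha|-1)\delta>2(|\beta|+1)\delta\ge-\eta$.
\end{proof}

\begin{lemma}\label{lem:lightest}
Let $Q$ be a directed path in $H_r$ from $y_r$ to $\set{z_r,\ldots,z_q}$. Then $Q$ weighs at least as much as $P_r$. If it has the same weight and ends at $z_r$, then $Q=P_r$.
\end{lemma}
\begin{proof}
Let $t$ be the round of $P_r$. Terminals have degree one, so $Q$ consists of the entry of $P_r$, then rail edges and links, and finally a drain that has not been reversed. Define the \emph{slack} of such an edge, other than the entry, as its weight minus the drop in $p_t$ along its direction in $H_r$.

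All these slacks are nonnegative. This is clear for rail edges. A link that has not been reversed belongs to a round at least $t$, and a reversed link to a round at most $t$, so \Cref{lem:cross} applies. A drain that has not been reversed belongs to a round $t''\ge t$. By (c), its weight is the height of its tail in round $t''$, which is at least that height in round $t$.

On $P_r$ all slacks are zero. Since heights telescope, the weight of $Q$ exceeds that of $P_r$ by the total slack of $Q$. This proves the first claim.

For the second, it suffices to show that a rail edge or link of zero slack that enters a vertex $e$ of $P_r$ must lie on $P_r$; we can then trace $Q$ backwards from $z_r$. A rail edge of zero slack lies in a leg of the current stage. These legs are vertex-disjoint by (a), so the edge lies on $P_r$. Now consider a link of another route that enters $e$ in $H_r$. That route also has a leg through $e$, which by (a) belongs to a different stage of the rail of $e$. If the link has not been reversed, then $e$ is its head in $H$, and the first part of \Cref{lem:cross} gives positive slack. If it has been reversed, then $e$ is its tail in $H$, and the second part does so.
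\end{proof}

\paragraph{Removing the weights.} Let $M$ be one more than the number of edges of $H$. Replace each edge of weight $\omega$ by a directed path with $M^2\omega+1$ edges, and lengthen the drain of $P_r$ by a further $Mr$ edges. A path from an origin to $z_{r'}$ that had weight $\omega$ and $\lambda$ edges now has length $M^2\omega+Mr'+\lambda$, where $r',\lambda<M$. Lengths are therefore compared first by weight and then by the index of the destination. By \Cref{lem:lightest}, the new plan is forced.

Every drain has positive weight, so $q\le W$. Also $q<M$. The size $E$ of the new plan thus satisfies
\[
q^2\le M^2\le E\le M^2W+Mq^2+M\le3M^2W.
\]
By \eqref{eqn:weight}, its cost is at least $M^2TK^44^K\ge M^2K^2W/49\ge K^2E/150$. Finally, each route has fewer than $K$ edges of weight zero, so $M\le(K+1)W+1$. As $W=2^{O(K)}$, we get $E=2^{O(K)}$.
\end{proof}

It remains to turn a forced plan into a sequence of goods.

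\begin{proof}[Proof of \Cref{thm:matching}]
Let $K$ be the largest power of two with $3\cdot2^{CK}\le m$, so that $K=\Omega(\log m)$. Take the plan of \Cref{lem:plan} and subdivide its edges uniformly so that its size $E$ lies in $[m/6,m/3]$. We still have $q^2\le E$, and the cost is $\Omega(m\log^2m)$.

\paragraph{The instance.} Each vertex other than a destination is represented by a \emph{group} of agents, as many as its out-degree in $H$. Each destination is represented by a group of $2q$ agents, one of whom is chosen independently and uniformly at random as its \emph{gate}. Goods arrive in three batches.
\begin{enumerate}
\item For each destination, there are $2q-1$ goods liked by its whole group.
\item For each edge of $H$, there is a good liked by the groups of both endpoints, except that at a destination only the gate likes it. These goods arrive in reverse topological order of their tails.
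\item For $r=1,\ldots,q$, there is a good liked only by the single agent of $y_r$.
\end{enumerate}
There are $E+2q^2\le m$ goods and equally many agents.

\paragraph{The execution.} The first batch leaves one agent of each destination empty-handed, independently of the choice of gates. With probability at least $1-q/(2q)=1/2$, none of these agents is a gate. Assume that this happens. When a good of the second batch arrives, an empty-handed agent likes it, and all such agents are in the group of its tail. So it goes to that group.

We claim that, when the $r$-th good of the third batch arrives, each edge's good is held in the group of its tail in $H_r$, and the empty-handed agents are one non-gate agent in each of $z_r,\ldots,z_q$. We have just shown this for $r=1$. Suppose it holds for $r$. A path in $G(\alloc)$ from the agent of $y_r$ to an empty-handed agent traces a walk in $H_r$ to one of $z_r,\ldots,z_q$, possibly with extra steps inside groups. It needs at least one such step, to leave the gate. Conversely, $P_r$ gives a path in $G(\alloc)$ with exactly one extra step. As the plan is forced, $\mnws$ transfers exactly the goods of $P_r$ and one good of $z_r$. This proves the claim for $r+1$.

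In this event the run ends with a perfect matching. By symmetry within the destination groups, a perfect matching exists for every choice of gates. The expected number of transfers is at least half the cost of the plan, so some fixed choice of gates achieves this bound.
\end{proof}

\section{General Setting}\label{sec:general}

We now allow large bundles. The goods of each level can be as troublesome as a whole matching instance, but less so as the level grows, because few agents can hold many goods.

\begin{theorem}\label{thm:general}
Let $L\ge1$ and $\ell=\min\{L,\floor{\sqrt m}\}$. Then
\[
R(m,L)=\Theta\!\left(m\,\ell\,\log^2\frac{2m}{\ell^2}\right).
\]
\end{theorem}

For the upper bound we compare the allocation with its fractional counterpart. A \emph{fractional MNW allocation} may split goods, and maximizes the product of the utilities of those agents who like at least one good. It divides each good entirely among the poorest agents who like it, since otherwise moving a small share would increase the product.

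Let $x^t$ be the utility vector of a fractional MNW allocation of the first $t$ goods, with $x^0=0$. For $U\subseteq\agents$, let $e_t(U)$ count those goods $g$ among the first $t$ with $N(g)\subseteq U$. For $\theta>0$, define
\[
\Gamma_t(\theta)=\sum_{i\in\agents}\max\{x^t_i-\theta,0\}.
\]
Part 3 of the next lemma reflects the theorem of \citet{HPPS20} that fractional MNW allocations round to integral ones. We include a direct proof.

\begin{lemma}\label{lem:fractional}
The following hold for all $t$.
\begin{enumerate}
\item $x^t_i\ge x^{t-1}_i$ for every agent $i$.
\item $\Gamma_t(\theta)=\max_{U\subseteq\agents}\,(e_t(U)-\theta|U|)$.
\item If $\alloc$ is an MNW allocation of the first $t$ goods and $c$ is a positive integer, then $\Gamma_t(c)=\sum_i\max\{|A_i|-c,0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For part 1, suppose that $S=\set{i:x^t_i<x^{t-1}_i}$ is nonempty. Then the total share of $S$ in some good decreases. So part of this good belongs to some $i\in S$ at time $t-1$, and part of it belongs to some $j\notin S$ at time $t$. This gives $x^{t-1}_i\le x^{t-1}_j\le x^t_j\le x^t_i$, a contradiction.

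For part 2, every $U$ satisfies $e_t(U)\le\sum_{i\in U}x^t_i$. Equality holds for $U=\set{i:x^t_i>\theta}$, because this set has no share in any good that is liked outside it.

For part 3, every $U$ satisfies $e_t(U)\le\sum_{i\in U}|A_i|$, with equality for the set $X_c$ of \Cref{lem:closed}. Now apply part 2.
\end{proof}

A path used at level $c$ consists, apart from its last agent, of agents with at least $c$ goods. It therefore has at most $m/c$ edges. The following lemma says that long paths are rare.

\begin{lemma}\label{lem:long}
Let $c$ and $h$ be positive integers with $2h\le m/c$. At most $\frac{2m}{h}\ln\frac{2m}{ch}$ goods of level $c$ cause $2h$ or more transfers.
\end{lemma}
\begin{proof}
Let $\varepsilon=\frac1h\ln\frac{2m}{ch}>0$. The claimed bound is $2\varepsilon m$, so we may assume that $\varepsilon<1/2$. Put $\theta=(1-\varepsilon)c$ and
\[
\Phi_t=\Gamma_t(\theta)-\Gamma_t(c)=\sum_{i\in\agents}\min\bigl\{\max\{x^t_i-\theta,0\},\,\varepsilon c\bigr\}.
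\]
We have $\Phi_0=0$, and $\Phi_t$ is nondecreasing by part 1 of \Cref{lem:fractional}. At most $m/\theta$ agents have utility above $\theta$, so $\Phi_t\le\varepsilon cm/\theta\le2\varepsilon m$. It suffices to show that $\Phi_t\ge\Phi_{t-1}+1$ whenever $g_t$ has level $c$ and causes at least $2h$ transfers.

Such a good only raises one bundle size from $c-1$ to $c$. By part 3, $\Gamma_t(c)=\Gamma_{t-1}(c)$. Let $U$ attain the maximum in part 2 for $\Gamma_{t-1}(\theta)$. If $N(g_t)\subseteq U$, then $\Gamma_t(\theta)\ge\Gamma_{t-1}(\theta)+1$ and we are done. So suppose that $N(g_t)\not\subseteq U$.

Let $\alloc$ be the allocation just before $g_t$ arrives. Let $B_r$ be the set of agents within distance $r$ of $N(g_t)$ in $G(\alloc)$, and let $b_r=|B_r\setminus U|$, so that $b_0\ge1$. For $r<2h$, every agent of $B_r$ holds at least $c$ goods. The goods held by $B_r\setminus U$ are liked only within $B_{r+1}$, and they are not counted by $e_{t-1}(U)$. Hence
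\[
e_{t-1}(U\cup B_{r+1})\ge e_{t-1}(U)+c\,b_r.
\]
By the choice of $U$, this implies $c\,b_r\le\theta\,b_{r+1}$, and so $b_{r+1}\ge e^{\varepsilon}b_r$. In particular, the integers $b_r$ strictly increase, which gives $b_{h-1}\ge h$. After $h$ more steps we obtain $b_{2h-1}\ge he^{\varepsilon h}=2m/c$. But at most $m/c$ agents can hold $c$ or more goods, a contradiction.
\end{proof}

We can now prove both halves of the theorem.

\begin{proof}[Proof of \Cref{thm:general}]
We begin with the bound on the number of transfers, and then construct matching instances.

\paragraph{Upper bound.} Bundle sizes never decrease. So all levels are at most $L$, and at most $m/c$ goods have level $c$.

Fix a level $c\le\ell$. Paths with fewer than $2c$ edges contribute at most $2m$ transfers. Every other path has a length in $[2h,4h)$ for some $h\in\set{c,2c,4c,\ldots}$ with $2h\le m/c$. There are at most $\log(m/c^2)$ such values of $h$, and by \Cref{lem:long} each contributes at most $8m\ln(2m/c^2)$ transfers. Level $c$ therefore costs $O(m\log^2(2m/c^2))$. Moreover,
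\[
\sum_{c=1}^{\ell}\log^2\frac{2m}{c^2}\le2\ell\log^2\frac{2m}{\ell^2}+8\sum_{c=1}^{\ell}\log^2\frac{\ell}{c}=O\!\left(\ell\log^2\frac{2m}{\ell^2}\right),
\]
because the last sum is at most $\ell\int_0^1\log^2(1/x)\,dx=O(\ell)$.

Levels $c>\ell$ occur only if $\ell=\floor{\sqrt m}$. Each of them costs at most $(m/c)^2$, for a total of $O(m^2/\ell)=O(m\ell)$.

\paragraph{Lower bound: the instance.} For $\ell\le2$ the bound follows from \Cref{thm:matching}. Otherwise, let $\mu$ be the largest integer with $3\mu\le\ell$ and $12\mu^22^{2C}\le m$, so that $\mu=\Theta(\ell)$. Let $K\ge2$ be the largest power of two with $12\mu^22^{CK}\le m$, so that $K=\Omega(\log(2m/\ell^2))$. Take the plan of \Cref{lem:plan}, of size $E_0$, and subdivide each edge into $\floor{m/(12\mu E_0)}\ge\mu$ edges. The resulting forced plan has size $E$ with
\[
q\mu\le E\qquad\text{and}\qquad \frac{m}{24\mu}\le E\le\frac{m}{12\mu},
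\]
and its cost is at least $K^2E/150$.

Represent each vertex $v$ by a group of $a_v$ agents, where $a_v=\mu$ for terminals and $a_v$ is the degree of $v$ otherwise. There are at most $2E+2q\mu\le4E$ agents. Each edge is represented by $\mu$ \emph{edge goods}, liked by the groups of both endpoints. A \emph{filler} for $v$ is a good liked only by the group of $v$. Say that an allocation is \emph{at rest at $c$} if every agent has exactly $c$ goods and every edge good is held in the group of its tail in $H$.

The key observation is that if the goods so far admit an allocation at rest at $c$, then every MNW allocation is at rest at $c$. Indeed, an MNW allocation is leximin, so it also gives every agent exactly $c$ goods. Fillers cannot leave their groups, so each group holds as many edge goods as it does at rest. The edge goods held at the heads of their edges therefore form a circulation in $H$. As $H$ is acyclic, there are none.

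First, all edge goods arrive, together with $\mu(a_v-\operatorname{outdeg}_H(v))$ fillers for each $v$. By the observation, the allocation is then at rest at $\mu$. We continue with $\mu$ \emph{cycles}, each made of three steps.
\begin{enumerate}
\item Every vertex $v$ other than a destination receives $a_v$ fillers.
\item For $r=1,\ldots,q$ in turn, $y_r$ receives $\mu$ fillers.
\item Further fillers arrive, until every vertex $v$ has received $2a_v$ in this cycle.
\end{enumerate}
By the observation, a cycle that starts at rest at $c$ ends at rest at $c+2$. The final bundles have size $3\mu\le L$, and there are at most $12\mu E\le m$ goods.

\paragraph{Lower bound: the cost of a cycle.} Consider a cycle that starts at rest at $c$. In step 1, each filler is liked by an agent with $c$ goods, the minimum, so nothing is transferred. Afterwards the agents of the destinations have $c$ goods and all others have $c+1$.

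We show by induction that, in step 2, each filler for $y_r$ moves one good forward along every edge of $P_r$ and ends at an agent of $z_r$. When such a filler arrives, the agents with $c$ goods are those of $z_{r+1},\ldots,z_q$ and at least one agent of $z_r$. Every edge outside $P_r$ has all its goods at its tail in $H_r$, and every edge of $P_r$ still has at least one good there. So $P_r$ gives a path of the same length in $G(\alloc)$ to an agent with $c$ goods.

Any competing path traces a walk that uses edges of $H_r$, reversed edges of $P_r$, and steps inside groups. Since $P_r$ is a shortest path, only steps of the first kind can increase the distance from $y_r$ in $H_r$, and they increase it by at most one. A walk with a step of another kind is therefore longer than $P_r$. As the plan is forced, $\mnws$ follows $P_r$.

Each cycle thus causes at least $\mu K^2E/150$ transfers. The total is at least $\mu^2K^2E/150=\Omega(m\mu K^2)$, as required.
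\end{proof}

For very large bundles, the rule is as good as any. Theorem~4 of \citet{BHR19} states that, for every $L\le\sqrt{m/2}$ divisible by $4$, there is a sequence of $m$ goods with optimal maximum load $L$ on which any algorithm that keeps the maximum load minimal makes $\Omega(mL)$ changes, even if it knows the sequence in advance. MNW allocations minimize the maximum load, so \Cref{thm:general} gives the following.

\begin{corollary}\label{cor:optimal}
The optimal worst-case number of transfers for maintaining an MNW allocation of $m$ arriving goods is $\Theta(m^{3/2})$. The same holds for maintaining an allocation of minimum maximum load. The rule $\mnws$ attains both bounds.
\end{corollary}

\section{Discussion}

We have determined the cost of maintaining maximum Nash welfare along shortest paths for all bundle sizes. At one end of the range, the shortest augmenting path protocol makes $\Theta(m\log^2 m)$ transfers, a logarithmic factor more than conjectured. At the other end, the same rule makes $\Theta(m^{3/2})$ transfers and is optimal.

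When $L=o(\sqrt m)$, our lower bound concerns this particular rule. It exploits the rule's refusal to take a slightly longer path now in order to save transfers later, and we do not determine the best cost achievable by an arbitrary algorithm in that range. \emph{What is that cost, and does randomization lower it?}

A second question concerns incentives. The group strategyproof rule of \citet{HPPS20} chooses among MNW allocations by a fixed priority order on the agents, whereas $\mnws$ chooses by distance, and we make no claim that it is truthful. It would be interesting to know how many additional transfers truthfulness requires.

\end{document}
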